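\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\Pr}{\mathbb P}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Bootstrap percolation difficulty in higher dimensions: Exponent and algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

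\begin{document}
\maketitle

\begin{abstract}
Critical bootstrap percolation models on $\Z^d$ are classified by their resistance $r\in\{2,\dots,d\}$: on a torus of side $n$ the critical probability is $(\log_{(r-1)}n)^{-\Theta(1)}$. Balister, Bollob\'as, Morris and Smith, who proved this, announced that the exponent is uncomputable for $r<d$. They posed the problem of determining it for $r=d$, where they expected it to be computable. This was known only in the plane. We solve the problem in every dimension. We define an integer $\alpha$, the difficulty of the model, prove that the critical probability is $(\log_{(d-1)}n)^{-1/\alpha}$ up to a power of $\log_{(d)}n$, and give an algorithm computing $\alpha$. The algorithm and both bounds rest on an extension of the one-dimensional reduction used by Hartarsky and Mezei to compute planar difficulties.
\end{abstract}

\section{Introduction}
\subsection{Background}
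Bootstrap percolation describes an infection spreading on a lattice by a local monotone rule. In the general setting of Bollob\'as, Smith and Uzzell~\cite{BSU}, a model is given by an \emph{update family} $\cU$, consisting of finitely many non-empty finite subsets of $\Z^d\setminus\{0\}$, its \emph{rules}. Starting from a set $A$ of infected sites, at each step we infect every $x$ such that $x+U$ is entirely infected for some $U\in\cU$. We write $[A]$ for the set of sites eventually infected and call $A$ \emph{closed} if $[A]=A$. Under $\Pr_p$ the sites belong to $A$ independently with probability $p$. Running the process on a torus, one defines
\[p_c(n)=\inf\big\{p:\Pr_p\big([A]=(\Z/n\Z)^d\big)\ge1/2\big\}.\]

The rough behaviour of $p_c(n)$ is governed by half-spaces. A \emph{flag} of length $k\in\{0,\dots,d\}$ is a sequence $u=(u_1,\dots,u_k)$ of pairwise orthogonal non-zero vectors of $\R^d$, each considered up to a positive factor. Let $u^\perp$ be the space orthogonal to all of them and set
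\[\bH_u=\big\{x\in\Z^d:(\<x,u_1\>,\dots,\<x,u_k\>)<0\text{ lexicographically}\big\},\qquad \bL_u=\Z^d\cap u^\perp.\]
The empty flag has $\bH_\varnothing=\varnothing$ and $\bL_\varnothing=\Z^d$. The \emph{children} of $u$ are the flags $(u,v)$ with $v\in u^\perp\setminus\{0\}$. We call $u$ \emph{stable} if $\bH_u$ contains no rule, or equivalently if $\bH_u$ is closed. Put $r(u)=0$ for unstable flags, $r(u)=1$ for stable flags of length $d$, and otherwise
\[r(u)=1+\min_{w\in u^\perp\setminus\{0\}}\ \max_{v\in u^\perp,\ \<v,w\>>0}r(u,v).\]
The \emph{resistance} of $\cU$ is $r=r(\varnothing)$. This is \cite[Definition~2.4]{BBMSlower} in different notation, since $u$ is stable exactly when the direction $u_1+\eta_2u_2+\dots+\eta_ku_k$ is stable for $1\gg\eta_2\gg\dots\gg\eta_k>0$. The universality theorem of Balister, Bollob\'as, Morris and Smith~\cite{BBMSupper,BBMSsub,BBMSlower} states that the critical probability is bounded away from $0$ if $r=d+1$, and that otherwise
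\begin{equation}\label{eq:rough}
p_c(n)=(\log_{(r-1)}n)^{-\Theta(1)},
\end{equation}
where $\log_{(k)}$ is the $k$ times iterated logarithm.

For $d=r=2$ much more is known. Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS} found $p_c(n)$ up to a constant factor. The exponent in~\eqref{eq:rough} is $1/\alpha$ for an integer $\alpha$ called the difficulty. Hartarsky and Mezei~\cite{HM} showed that $\alpha$ is computable, although computing it is NP-hard.

For $r<d$, it is announced in~\cite{BBMSupper,BBMSlower} that the exponent, if it exists, is uncomputable. The introduction of~\cite{BBMSupper} poses the problem of determining the exponent in the remaining case $r=d$ and predicts that it is computable (see also \cite[Section~3]{BBMSlower}). For $d\ge3$ the exponent was known for particular models: the $d$-neighbour model~\cite{CC,CM,BBDM}, its modified version~\cite{Hol}, and the anisotropic models of van Enter and Fey~\cite{EF} and Blanquicett~\cite{Bla}. For general families with $r=d$, the best bounds we know of are those of~\cite{BBMSupper,BBMSlower},
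\[(\log_{(d-1)}n)^{-(d-1)-o(1)}\le p_c(n)\le(\log_{(d-1)}n)^{-\varepsilon(\cU)}\]
for some small $\varepsilon(\cU)>0$. They leave even the existence of the exponent open.

\subsection{Results}
We extend the notion of difficulty as follows.

\begin{defn}\label{def:alpha}
Let $u$ be a flag of length $d-1$. Its \emph{difficulty} $\alpha(u)$ is $0$ if $u$ is unstable and $\infty$ if both its children are stable. Otherwise it is the least size of a set $Z\subset\Z^d$ for which $\bar Z=[\bH_u\cup Z]\setminus\bH_u$ is infinite. For shorter flags we set
\begin{equation}\label{eq:alpha}
\alpha(u)=\min_{w\in u^\perp\setminus\{0\}}\ \max_{v\in u^\perp,\ \<v,w\>>0}\alpha(u,v).
\end{equation}
The \emph{difficulty} of $\cU$ is $\alpha=\alpha(\varnothing)$.
\end{defn}

For $d=2$ this gives the same $\alpha$ as~\cite{BDMS}. Note that $Z$ need not lie in the line $\bL_u$, nor in any plane containing it.

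As an example, take $1\le i\le a_1\le\dots\le a_d$. Let the neighbours of a site be the $a_k$ nearest sites in each direction $\pm e_k$, and infect sites with at least $i+a_2+\dots+a_d$ infected neighbours. A flag of $d-1$ signed basis vectors omitting $e_k$ has difficulty $i+a_k-a_1$. One finds $\alpha=i$, in agreement with~\cite{Bla}.

\begin{thm}\label{th:main}
Let $d\ge3$ and let $\cU$ be a $d$-dimensional update family of resistance $d$. Then $\alpha$ is a positive integer, and there is $C>0$ such that for all large $n$
\[\frac{(\log_{(d)}n)^{-C}}{(\log_{(d-1)}n)^{1/\alpha}}\le p_c(n)\le\frac{(\log_{(d)}n)^{C}}{(\log_{(d-1)}n)^{1/\alpha}}.\]
\end{thm}

A power of $\log_{(d)}n$ does occur in the example above when $a_1<a_2$ \cite{EF,Bla}. We do not determine this power in general.

\begin{thm}\label{th:algo}
The difficulty of an update family of resistance $d$ in dimension $d\ge3$ can be computed by an algorithm from the list of its rules.
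\end{thm}

Our starting point is the idea behind the algorithm of~\cite{HM}. Next to an infected half-plane the dynamics is one-dimensional, so by the pigeonhole principle a finite set either stays within an explicit distance of itself or produces a pattern which infects its own translate. Lemma~\ref{lem:1d} proves this dichotomy for the flags that matter in~\eqref{eq:alpha}. Its first alternative starts the proof of the lower bound on $p_c(n)$ and its second starts the proof of the upper bound, which is why the exponents match. Its explicit form gives the algorithm.

To pass from lines to $\Z^d$ we need two further tools. The first is a covering lemma (Lemma~\ref{lem:cover}). It builds on the covering algorithm of~\cite{BSU}, the icebergs of~\cite{BDMS,BBMSlower} and the trees of directions of~\cite{BBMSlower}, and it measures size with Toom's linear forms of zero sum~\cite{Toom,HS}. Its new feature is that icebergs are bounded by staircases whose steps are placed one at a time, away from the sites that could help them advance. This is what yields the exact exponent. The second tool is a growth mechanism (Proposition~\ref{prop:growth}). It follows the scheme of~\cite{Sch,BDMS,BBMSupper}, with a convex potential in place of the polytopes of~\cite{BBMSupper}. The proofs do not use~\eqref{eq:rough}.

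\section{Preliminaries}
From now on $d\ge3$ and $\cU$ has resistance $d$. Distances and diameters refer to the supremum norm $\|\cdot\|$, and $B(X,\rho)$ is the set of sites within distance $\rho$ of $X$. Fix an integer $D\ge2$ such that all rules lie in $B=B(0,D)$. Paths and connectedness refer to the graph joining sites at distance at most $D$. The letters $c$ and $C$ denote positive constants which may change from one occurrence to the next. They never depend on $p$ or on the scales under consideration. We omit integer parts where they are irrelevant.

\subsection{Flags}
Write $u|_i=(u_1,\dots,u_i)$ and $V_u=\spn(B\cap\bL_u)$. A flag is \emph{free} if all its extensions of length $d$ are unstable, so children of free flags are free. A direction $v$ is \emph{strongly stable} if every rule contains a site $y$ with $\<y,v\>>0$.

\begin{lem}\label{lem:flags}
Let $u$ be a flag of length $k\le d-1$.
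\begin{enumerate}
\item[(i)] We have $\alpha(u)\ge1$ if and only if $r(u)\ge d-k$, and $\alpha(u)=\infty$ if and only if $r(u)=d-k+1$. Finite difficulties are at most $D$. In particular, $1\le\alpha\le D$.
\item[(ii)] If $u_1$ is strongly stable, then $\alpha(u)=\infty$. Every direction which is not free is a limit of rational strongly stable directions.
\item[(iii)] If $u$ is free and $V_u\ne u^\perp$, then $\alpha(u)=0$.
\item[(iv)] Let $k\le d-2$, and let $u$ be either empty, or free with $V_u=u^\perp$. Then the minimum in~\eqref{eq:alpha} is attained at some $w\in\bL_u$. For every minimiser $w$, all children $(u,v)$ with $\<v,w\>>0$ are free.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $k=d-1$, and suppose that $u$ is stable and has an unstable child. Then some rule lies in the union of $\bH_u$ and a half-line of $\bL_u$, and meets that half-line. Hence $\bL_u$ is infinite and $D$ consecutive sites of it infect infinitely many others. This proves (i) for $k=d-1$. The rest follows by downward induction on $k$.

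(ii) If $u_1$ is strongly stable, all extensions of $u$ are stable. If $(v_1,\dots,v_d)$ is a stable flag, then $\sum_i\eta^{i-1}v_i$ is strongly stable for small $\eta>0$, and strong stability is an open condition.

(iii) We use induction on $\dim V_u$. If $V_u=\{0\}$, then $\bH_u\cap B$ does not change when $u$ is extended, so $u$ is unstable and $\alpha(u)=0$. Otherwise $k\le d-2$ and we take any $w\in V_u\setminus\{0\}$. If $\<v,w\>>0$, then $\dim V_{(u,v)}\le\dim V_u-1<\dim(u,v)^\perp$, so $\alpha(u,v)=0$.

(iv) By (ii), a vector $w\in u^\perp\setminus\{0\}$ is a minimiser if and only if $\<v,w\>\le0$ for all free children with $\alpha(u,v)>\alpha(u)$ and, when $u$ is empty, for all strongly stable $v$. By (iii), the former directions are rational and finite in number. The latter form a finite union of open rational polyhedral cones. So the minimisers are the non-zero elements of a rational polyhedral cone, and one of them is integral. The last assertion follows from (ii).
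\end{proof}

Call a flag of length at most $d-1$ \emph{essential} if all its non-empty initial segments are free and have positive difficulty. By (iii), each $(u|_i)^\perp$ is then spanned by sites of $B$. So essential flags are rational and finite in number.

For $1\le a\le\alpha$, an \emph{$a$-tree} is a finite non-empty set $\cT$ of rational flags of length at most $d-1$, closed under taking initial segments, such that
\begin{itemize}
\item every $u\in\cT$ has $\alpha(u)\ge a$, and is essential or starts with a strongly stable direction;
\item for $u\in\cT$ of length at most $d-2$, the set $\cT(u)=\{v:(u,v)\in\cT\}$ meets the half-space $\{\<\cdot,w\>>0\}$ for every $w\in u^\perp\setminus\{0\}$.
\end{itemize}
Such a tree can be built from the root. If $u$ starts with a strongly stable direction, any rational children will do. If $u$ is essential and $\alpha(u)\ge a$, each half-space contains some $v$ with $\alpha(u,v)\ge a$. Either $(u,v)$ is essential, or $u$ is empty and (ii) allows us to replace $v$ by a rational strongly stable direction. By compactness finitely many children suffice. The same construction gives a $1$-tree containing all essential flags.

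Since $0$ is interior to the convex hull of $\cT(u)$ in $u^\perp$, we may and do scale the elements of $\cT(u)$ to be integer vectors with sum $0$.

\subsection{A covering lemma}
Fix an $a$-tree $\cT$, and let $C_0$ be $20$ times the largest $\ell^1$ norm of its vectors. Let $\cH_k$ be the collection of all translates of the sets $\bH_u$ with $u\in\cT$ of length at most $k$. All these sets are closed. For $(u,v)\in\cT$, $x\in\Z^d$ and $b\in\R$, the set
\[H_{u,v}(x,b)=(x+\bH_u)\cup\{y\in x+\bL_u:\<y,v\>\le b\}\]
is a translate of $\bH_{(u,v)}$. In particular, $\bH_u\cup\bL_u$ is a translate of $\bH_u$ for non-empty $u\in\cT$.

Fix $A\subset\Z^d$ and a scale $s\ge D$. For $G\subset\Z^d$, a \emph{$G$-cluster} is a finite connected set $K$, disjoint from $G$, whose sites can be ordered so that each one is in $A$ or is infected in one step by $G$ and the earlier ones. This property depends only on $A\cap K$ and $G\cap B(K,D)$. If $G$ is closed, then $K$ meets $A$. A cluster is \emph{small} if its diameter is less than $s$ and \emph{medium} if its diameter is in $[s,4s]$. Let $G^+$ be the union of $G$ and all small $G$-clusters, so that $A\subset G^+$. We use three facts, the last two being of Aizenman--Lebowitz type~\cite{AL}.
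\begin{enumerate}
\item[(F1)] If $x\in G^+$ and $G\cap B(x,2s)\subset G'$, then $x\in(G')^+$.
\item[(F2)] If $x\notin G^+$ and $x+U\subset G^+$ for a rule $U$, then $x$ lies in a medium $G$-cluster.
\item[(F3)] Every path in $G^+\setminus G$ of diameter at least $s$ starts in a medium $G$-cluster.
\end{enumerate}
For (F1), if $K\ni x$ is a small $G$-cluster, then the components of $K\setminus G'$ are $G'$-clusters. For (F2), unite $x$ with small clusters covering $(x+U)\setminus G$. For (F3), unite small clusters containing the successive sites of the path until the diameter first reaches $s$.

\begin{lem}\label{lem:cover}
Let $k\le d-2$ and $M\ge C_0s$. Let $W\subset\Z^d$ be finite and $X=B(W,8s)$. Call $H\in\cH_{k+1}$ \emph{clean} if all medium $H$-clusters are contained in $X$. Assume that
\begin{enumerate}
\item[(a)] every element of $\cH_k$ is clean;
\item[(b)] for all $(u,v)\in\cT$ of length $k+1$ and all $x\in\Z^d$, every closed interval of length $M$ contains some $b$ for which $H_{u,v}(x,b)$ is clean.
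\end{enumerate}
Then for every $H\in\cH_k$ the components of $[H\cup A]\setminus H$ have diameter at most $M^C(|W|+1)$, where $C$ is computable from $\cT$.
\end{lem}
\begin{proof}
By (a), the conclusion of (b) also holds for shorter flags. We may assume that $H=\bH_u$, with $u$ of length $j\le k$. Let $I=[H\cup A]$. Put $F_i=\bH_{u|_i}\cup\bL_{u|_i}$ for $0\le i\le j$ and $F_{j+1}=H$. Then $\Z^d=F_0\supset\dots\supset F_{j+1}$, and $F_i\in\cH_k$ for $i\ge1$.

The \emph{weight} of a collection of sets $E$ is $\sum_E(\diam E+1)$. We construct sets $X=X_0\subset\dots\subset X_{j+1}$, each the union of a collection of weight at most $M^C|W|$, such that
\begin{equation}\label{eq:ind}
I\subset F_i^+\cup X_i.
\end{equation}
This is enough. Indeed, by (F3) and (a), any path in $I\setminus H$ avoiding $X_{j+1}$ then has diameter less than $s$. Cut an arbitrary path in $I\setminus H$ at its last visits to the sets $E$ forming $X_{j+1}$. This shows that its ends are at distance at most $s+\sum_E(\diam E+s+2D)$.

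For $i=0$,~\eqref{eq:ind} is trivial. Assume it for some $i\le j$, and write $u'=u|_i$ and $\Gamma=F_i\setminus F_{i+1}$. If $i=j$, then $\Gamma=\bL_{u'}$. If $i<j$, then $\Gamma=\{x\in\bL_{u'}:h(x)\ge1\}$, where $h$ is the positive multiple of $\<\cdot,u_{i+1}\>$ mapping $\bL_{u'}$ onto $\Z$.

\paragraph{Droplets.} Consider two families of linear forms,
\[\Phi_0=\{\<\cdot,v\>:v\in\cT(u')\},\qquad\Phi_1=\{3Mh+\<\cdot,v\>:v\in\cT(u|_{i+1})\},\]
the second being used only if $i<j$. Their sums are $0$ and $3M|\Phi_1|h$, so both are non-negative on $\Gamma$. Choose $t\le CM^2$ such that each form varies by at most $t-M$ on sets of diameter $30s$. For a finite non-empty $Y\subset\Gamma$ and a \emph{type} $\epsilon\in\{0,1\}$, define a size and a \emph{droplet} by
\[\sigma_\epsilon(Y)=\sum_{\phi\in\Phi_\epsilon}\max_Y\phi,\qquad P_\epsilon(Y)=\Big\{x\in\Gamma:\phi(x)\le\max_Y\phi+t\text{ for all }\phi\in\Phi_\epsilon\Big\}.\]
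For $x,y\in P_\epsilon(Y)$ and $\phi\in\Phi_\epsilon$ we have
\[\phi(x-y)\le\sum_{\psi\in\Phi_\epsilon}\Big(\max_Y\psi+t-\psi(y)\Big)\le\sigma_\epsilon(Y)+Ct.\]
If $\epsilon=1$, we also have $0<3Mh\le\sigma_1(Y)+Ct$ on the droplet. By the second property of trees, it follows that
\begin{equation}\label{eq:diam}
\diam P_\epsilon(Y)\le C(\sigma_\epsilon(Y)+t).
\end{equation}

Start with the droplets $P_0(Y)$ for the non-empty sets $Y=\Gamma\cap B(E,10s)$, where $E$ ranges over the collection forming $X_i$. Note that $\sigma_0(Y)\le C\diam Y$. Perform the following operations as long as possible.
\begin{itemize}
\item If $P_\epsilon(Y)$ and $P_{\epsilon'}(Y')$ are within distance $30s$, replace them by $P_{\max(\epsilon,\epsilon')}(Y\cup Y')$.
\item If $P_0(Y)$ is within distance $30s$ of $\bL_{u'}\setminus\Gamma$, replace it by $P_1(Y)$.
\end{itemize}
The number of operations is at most twice the initial number of droplets.

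When two droplets of the same type $\epsilon$ merge, some $x\in\Gamma$ satisfies $\phi(x)\le\min(\max_Y\phi,\max_{Y'}\phi)+2t$ for all $\phi\in\Phi_\epsilon$. As $\sum_\phi\phi(x)\ge0$, we get
\[\sigma_\epsilon(Y\cup Y')\le\sigma_\epsilon(Y)+\sigma_\epsilon(Y')+Ct.\]
The forms in $\Phi_1$ are $CM$-Lipschitz. So when $P_0(Y)$ merges with $P_1(Y')$,~\eqref{eq:diam} gives
\[\sigma_1(Y\cup Y')\le\sigma_1(Y')+CM(\sigma_0(Y)+t).\]
Similarly, in the second operation $\sigma_1(Y)\le CM(\sigma_0(Y)+t)$, since the sum of $\Phi_1$ is non-positive on $\bL_{u'}\setminus\Gamma$.

Now add up the sizes of all droplets, multiplying those of type $0$ by $C_1M$ for a large constant $C_1$. Each operation increases this sum by at most $CMt$. Let $X_{i+1}$ be the union of $X_i$ and the sets $B(P,10s)$, for $P$ a final droplet. By~\eqref{eq:diam} it has the required weight.

\paragraph{Barriers.} Let $P=P_\epsilon(Y)$ be a final droplet, let $\phi\in\Phi_\epsilon$ correspond to the vector $v$, and let $m=\max_Y\phi$. We construct a set $G$, called a \emph{barrier} of $P$, such that
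\begin{equation}\label{eq:barrier}
F_{i+1}\cup\{x\in\Gamma:\phi(x)\le m\}\subset G\subset F_{i+1}\cup\{x\in\Gamma:\phi(x)\le m+M\}
\end{equation}
and such that $G$ agrees with a clean set on each ball $Q=B(x,5s)$ with $x\in B(P,10s)$.

If $\epsilon=0$, take $G=F_{i+1}\cup H_{u',v}(0,b)$, where $b\in[m,m+M]$ makes the second set clean. The two agree on $Q$, because $F_{i+1}=\bH_{u'}\cup(\bL_{u'}\setminus\Gamma)$ and $Q$ misses $\bL_{u'}\setminus\Gamma$.

If $\epsilon=1$, fix $z\in\bL_{u'}$ with $h(z)=1$. For each $n\ge1$ choose $b_n\in[m-3Mn,m-3Mn+M]$ such that $H_n=H_{u|_{i+1},v}(nz,b_n)$ is clean. Let $G$ be the staircase
\[G=F_{i+1}\cup\{x\in\Gamma:\<x,v\>\le b_{h(x)}\}.\]
It satisfies~\eqref{eq:barrier}. Let $n\ge1$ be minimal with $b_{n+1}<\min_Q\<\cdot,v\>$. If $n\ge2$, then $\max_Q\<\cdot,v\>\le b_n+M\le b_{n-1}$. Hence, within $Q$, the set $G$ contains the layers of $\Gamma$ with $h<n$ and misses those with $h>n$. So $G\cap Q=H_n\cap Q$.

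\paragraph{Tracing infections back.} The sets \emph{admissible} at a site $x$ are the barriers of $P$ if $x\in B(P,10s)$ for a final droplet $P$, and $F_{i+1}$ if there is no such droplet. Call $x$ \emph{exposed} if $x\in I\cap F_i^+$ and $x\notin G^+$ for some $G$ admissible at $x$. To obtain~\eqref{eq:ind} for $i+1$, it suffices to show that no site is exposed.

Suppose that $x$ is an exposed site of least infection time, and let $G$ be as above. By (F1) there is $x'\in B(x,2s)$ in $F_i\setminus G\subset\Gamma$. By~\eqref{eq:barrier} and the separation of the final droplets, $x'$ belongs to none of the sets $Y$. Therefore $\dist(x',X_i)>10s$ and $\dist(x,X_i)>8s$. Since $G$ agrees with a clean set on $B(x,5s)$, the site $x$ lies in no medium $G$-cluster.

As $H\cup A\subset G^+$, the site $x$ was infected by some rule $U$. By (F2), some $y\in x+U$ is not in $G^+$. This site was infected before $x$. It lies outside $X_i$, so $y\in F_i^+$ by~\eqref{eq:ind}. If some $G'$ admissible at $y$ satisfies $G'\cap B(y,2s)\subset G$, then $y$ is exposed by (F1), which is a contradiction.

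If $y$ is not within $10s$ of a droplet, take $G'=F_{i+1}$. If both $x$ and $y$ are, the droplet is the same and we take $G'=G$. In the remaining case $9s<\dist(y,P)\le10s$ for some $P=P_\epsilon(Y)$. If $B(y,2s)$ misses $\Gamma$, any barrier of $P$ works. Otherwise $B(y,2s)$ contains a site of $\Gamma\setminus P$, at which some $\phi\in\Phi_\epsilon$ exceeds $\max_Y\phi+t$. Then $\phi>\max_Y\phi+M$ on the whole ball, and the corresponding barrier works by~\eqref{eq:barrier}.
\end{proof}

\begin{cor}\label{cor:finite}
There is a computable constant $C$ such that $[H\cup Z]\setminus H\subset B(Z,C|Z|)$ for all $H\in\cH_{d-2}$ and all finite $Z\subset\Z^d$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:cover} with $k=d-2$, $A=W=Z$, $s=D$ and $M=C_0D$. The elements of $\cH_{d-1}$ are clean because their clusters meet $Z$. Every component of $[H\cup Z]\setminus H$ also meets $Z$.
\end{proof}

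\section{Decidability: proof of Theorem~\ref{th:algo}}
The next lemma extends the dichotomy of \cite[Section~2]{HM}. The pigeonhole step comes from that paper. What needs to be added is the confinement of the process to a strip.

\begin{lem}\label{lem:1d}
Let $u$ be a flag of length $d-1$ in an $a$-tree and let $n\ge1$. One can compute $L$ such that every $Z\subset\Z^d$ with $|Z|\le n$ satisfies one of the following.
\begin{enumerate}
\item[(1)] $\bar Z\subset B(Z,L)$.
\item[(2)] There are a finite non-empty $S\subset\bar Z$ and $e\in\bL_u\setminus\{0\}$ with $S+e\subset[\bH_u\cup S]$, so $\bar Z$ is infinite. Moreover, $u$ is essential and $\dist(Z,\bL_u)\le L$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $u=(u',v)$ and $F=\bH_{u'}\cup\bL_{u'}$. By Corollary~\ref{cor:finite}, both $[F\cup Z]\setminus F$ and $[\bH_{u'}\cup Z]\setminus\bH_{u'}$ lie in $Z^*=B(Z,Cn)$. Choose an integer $b\ge0$ such that no ball $B(x,D)$ meeting $Z^*$ meets both $\{\<\cdot,v\>\le b\}$ and $\{\<\cdot,v\>>b\}$. Each site of $Z$ excludes at most $Cn$ values, so we may take $b\le Cn^2$.

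Let $G$ agree with $[F\cup Z]$ on $\{\<\cdot,v\>\le b\}$ and with $[\bH_{u'}\cup Z]$ elsewhere. On every ball $B(x,D)$ it agrees with one of these two closed sets or with the closed set $H_{u',v}(0,b)$. So $G$ is closed. As it contains $\bH_u\cup Z$, we obtain
\begin{equation}\label{eq:strip}
\bar Z\subset Z^*\cup\Sigma,\qquad\text{where }\Sigma=\{x\in\bL_{u'}:0\le\<x,v\>\le b\}.
\end{equation}

Take $e_0\in\bL_u\setminus\{0\}$ with $|\<y,e_0\>|\le\<e_0,e_0\>$ for all $y\in B$. Cut the strip $\Sigma$ into the finite blocks
\[\Sigma_j=\{x\in\Sigma:j\le\<x,e_0\>/\<e_0,e_0\><j+1\}=\Sigma_0+je_0.\]
Call $\Sigma_j$ \emph{quiet} if $\dist(\Sigma_j,Z^*)>D$. By~\eqref{eq:strip}, infections in a quiet block $\Sigma_j$ only use sites of $\bH_u\cup\Sigma_{j-1}\cup\Sigma_j\cup\Sigma_{j+1}$. Set $J=2^{|\Sigma_0|}$.

If $L$ is large enough in terms of $n$, $e_0$ and the bound on $b$, and (1) fails, then $\bar Z$ meets a block $\Sigma_j$ such that $\Sigma_{j-J},\dots,\Sigma_{j+J+1}$ are quiet. Infect sites one at a time and stop at the first infection in $\Sigma_j\cup\Sigma_{j+1}$. Assume that it occurs in $\Sigma_j$, the other case being symmetric. Let $S_i$ be the infected part of $\Sigma_i$ at that moment. Since $S_{j+1}=\varnothing$, we have
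\[S_{i'}\subset[\bH_u\cup S_i]\qquad\text{for }j-J\le i<i'\le j.\]
As $S_j\ne\varnothing$ and $\bH_u$ is closed, none of these $J+1$ sets is empty. Two of them satisfy $S_{i'}=S_i+(i'-i)e_0$, which gives $S$ and $e$.

Since $d\ge3$, the strip is orthogonal to $u_1$. One of its sites was infected using only $\bH_u\cup\Sigma\subset\{\<\cdot,u_1\>\le0\}$. So $u_1$ is not strongly stable, and $u$ is essential. Finally, by~\eqref{eq:strip} the first infected site of $\Sigma$ is within distance $D$ of $Z^*$. This gives $\dist(Z,\bL_u)\le L$ for $L$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:algo}]
Strong stability, freeness and the inequalities $r(u)\ge j$ are first-order properties over the ordered field $\R$, so they are decidable by Tarski's theorem~\cite{Tar}. By Lemma~\ref{lem:flags}(i) and (iii), we can therefore list the essential flags. We can then find a $1$-tree containing them by exhaustive search.

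\paragraph{Algorithm.} Let $u$ be essential of length $d-1$, and let $L$ be given by Lemma~\ref{lem:1d} for $n=D$. Up to translation by $\bL_u$, there are finitely many sets $Z$ with
\[|Z|\le D,\qquad\diam Z\le2D(L+D),\qquad\dist(Z,\bL_u)\le L.\]
For each of them run the process from $\bH_u\cup Z$ until it stops or infects a new site outside $B(Z,L)$. Since $\bH_u$ is closed, each step involves finitely many sites. Return as $\alpha(u)$ the least size of a set for which the second outcome occurs.

Then treat the other essential flags $u$ in order of decreasing length. Return the least $a\ge1$ for which there is $w\in u^\perp\setminus\{0\}$ such that all children with $\<v,w\>>0$ are free and the essential ones among them have difficulty at most $a$. This is again a first-order condition.

\paragraph{Correctness.} Let $u$ be essential of length $d-1$. By Lemma~\ref{lem:1d}, the second outcome occurs exactly when $\bar Z$ is infinite. Let $Z$ be a set of least size with $\bar Z$ infinite. Then $|Z|\le D$ and $\dist(Z,\bL_u)\le L$. Suppose that $Z$ splits into non-empty parts $Z_1,Z_2$ at distance more than $2(L+D)$. Both parts satisfy (1), so $\bH_u\cup\bar Z_1\cup\bar Z_2$ is closed and $\bar Z$ is finite, a contradiction. Hence $\diam Z\le2D(L+D)$, and a translate of $Z$ is examined.

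The second stage is correct by Lemma~\ref{lem:flags}(iv), because a free child of an essential flag is essential or has difficulty $0$.
\end{proof}

\section{Lower bound: proof of Theorem~\ref{th:main}}
Fix an $\alpha$-tree $\cT$, let $p$ be small and write $\lambda=\log(1/p)$. A site $x$ is \emph{$(k,s)$-bad} if it lies in an $H$-cluster of diameter in $[s,4s]$ for some $H\in\cH_k$. This event is increasing and depends only on $A\cap B(x,4s)$. Denote its probability by $\pi_k(s)$.

An $H$-cluster $K$ is contained in $[H\cup(A\cap K)]\setminus H$. By Corollary~\ref{cor:finite}, its diameter is bounded if $H\in\cH_{d-2}$ and $|A\cap K|\le\alpha d$. Its diameter is also bounded if $H\in\cH_{d-1}$ and $|A\cap K|<\alpha$, since alternative (2) of Lemma~\ref{lem:1d} is then impossible. So there is a constant $s_*\ge D$ with
\begin{equation}\label{eq:base}
\pi_{d-1}(s_*)\le Cp^\alpha,\qquad\pi_{d-2}(s_*)\le Cp^{\alpha d+1}.
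\end{equation}

A box of side close to $p^{-\alpha}$ may contain many $(d-1,s_*)$-bad sites, so we cannot afford to put them all in $W$. However, most lines through the box avoid them, and condition (b) of Lemma~\ref{lem:cover} asks for no more.

\begin{lem}\label{lem:first}
For $S=p^{-\alpha}\lambda^{-d}$ we have $\pi_{d-2}(S)\le\exp(-S/\log^CS)$.
\end{lem}
\begin{proof}
Let $s=s_*$, $q=\lceil(\alpha d+1)\lambda\rceil$ and $M=C_0sq$, and let $C_2$ be a large constant. A \emph{row} is a set of $q$ sites which are $(d-1,s)$-bad, are at mutual distances more than $8s$, and lie within distance $C_2M$ of one line parallel to $\bL_u$, for some $u\in\cT$ of length $d-1$. A \emph{defect} is a row or a single $(d-2,s)$-bad site. By~\eqref{eq:base}, the expected number of defects in $B(0,5S)$ is at most
\[CS^d\big((CSM^{d-1}p^\alpha)^q+p^{\alpha d+1}\big)\le CS^d\big((C/\lambda)^q+p^{\alpha d+1}\big)\le p.\]
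By independence, the probability that this box contains $n$ defects at mutual distances more than $8s$ is at most $p^n$.

Suppose that $0$ is $(d-2,S)$-bad. It remains so if we replace $A$ by $A\cap B(0,4S)$. This creates no new defects, and all remaining defects lie in $B(0,5S)$. Take a maximal family of defects at mutual distances more than $8s$. Let $W$ be its union and $X=B(W,8s)$, so that every defect meets $X$. We check the hypotheses of Lemma~\ref{lem:cover} for $k=d-2$. Condition (a) holds because each $(d-2,s)$-bad site is a defect.

Suppose that (b) fails for $(u,v)$, $x$ and $[b_0,b_0+M]$. For $0\le j<q$ let $b_j=b_0+C_0sj$, and choose a site $z_j\notin X$ in a medium $H_{u,v}(x,b_j)$-cluster. By (a), this set is not a cluster for $x+\bH_u$, nor for $x+(\bH_u\cup\bL_u)$. Hence $B(z_j,5s)$ contains a site of the plane $x+\bL_u$ with $\<\cdot,v\>\le b_j$ and one with $\<\cdot,v\>>b_j$. So $z_j$ is within distance $5s$ of that plane, and $|\<z_j,v\>-b_j|\le C_0s/4$. It follows that the $z_j$ are at mutual distances at least $10s$ and lie within $C_2M$ of a line parallel to $\bL_{(u,v)}$. They form a row disjoint from $X$, a contradiction.

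Lemma~\ref{lem:cover} now gives $S\le M^C(|W|+1)$. Since $M$ and $q$ are of order $\log S$, the family contains at least $S/\log^CS$ defects.
\end{proof}

The remaining steps each gain an exponential, as in the induction of Cerf and Cirillo~\cite{CC} and Cerf and Manzo~\cite{CM}.

\begin{lem}\label{lem:next}
Let $k\le d-3$ and $\gamma>0$. If $s$ is large and $\pi_{k+1}(s)\le\exp(-s/\log^\gamma s)$, then $S=\exp(s/\log^{\gamma+1}s)$ satisfies $\pi_k(S)\le\exp(-S/\log^CS)$.
\end{lem}
\begin{proof}
Suppose that $0$ is $(k,S)$-bad, and restrict $A$ to $B(0,4S)$ as before. Let $W\subset B(0,5S)$ be a maximal set of $(k+1,s)$-bad sites at mutual distances more than $8s$. Then all elements of $\cH_{k+1}$ are clean, and Lemma~\ref{lem:cover} with $M=C_0s$ gives $|W|\ge S/s^C$. Thus
\[\pi_k(S)\le\big(CS^d\pi_{k+1}(s)\big)^{S/s^C}\le e^{-S/s^C}.\]
It remains to note that $s\le\log^2S$.
\end{proof}

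Start from $s_{d-2}=p^{-\alpha}\lambda^{-d}$. The two lemmas give constants $\gamma_k$ and scales $s_{k-1}=\exp(s_k/\log^{\gamma_k+1}s_k)$, for $k=d-2,\dots,0$, such that $\pi_k(s_k)\le\exp(-s_k/\log^{\gamma_k}s_k)$. Given a large $n$, choose $p$ so that $s_{-1}=n$. Then $n^d\pi_0(s_0)\to0$, so with high probability no site of the torus is $(0,s_0)$-bad.

On this event apply (F2) and (F3) to the periodic extension of $A$, with $s=s_0$. They show that $\varnothing^+\supset A$ is closed and has bounded components. So $A$ does not infect the torus, and $p_c(n)\ge p$. Finally,
\[\log_{(d-1)}n\sim\log s_{d-3}=\Theta\big(p^{-\alpha}\lambda^{-d-\gamma_{d-2}-1}\big),\]
which gives the lower bound of Theorem~\ref{th:main}.\qed

\section{Upper bound: proof of Theorem~\ref{th:main}}
\subsection{Deterministic growth}
Write points of $\Z^m$ as $x=(x',x_m)$ with $x'\in\Z^{m-1}$, and let
\[Q(R,L)=\{x\in\Z^m:\|x'\|\le R,\ |x_m|\le L\}.\]

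\begin{lem}\label{lem:tube}
Let $m,R\ge2$ be integers and let $\cX$ be a family of subsets of $Q(R,R)$. The following statements hold with $W=R^{C(m)}$. If $m=2$, they also hold with $W=2R|\cX|$.
\begin{enumerate}
\item[(i)] Suppose that for each $\xi\in\R^{m-1}$ some $X\in\cX$ satisfies $\<\xi,y'\>+y_m<0$ for all $y\in X$. Then, for any $L$, the process with rules $\cX$, started from $Q(W,R)$ and only allowed to infect sites of $Q(W,L)$, infects $(0,j)$ for all $0\le j\le L$.
\item[(ii)] Suppose that for each $\xi\in\R^{m-1}\setminus\{0\}$ some $X\in\cX$ satisfies $\<\xi,y'\>< 0$ for all $y\in X$. If $\|x'\|>W$, then some $X\in\cX$ satisfies $\|x'+y'\|_2<\|x'\|_2$ for all $y\in X$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that the hypothesis of (i) remains true with ``$\le-\delta$'' in place of ``$<0$'', where $1/\delta=m\cdot m!\,R^m$. Otherwise there are $\xi$ and points $y^X\in X$, one for each $X\in\cX$, with $\<(\xi,1),y^X\>>-\delta$. By hypothesis, no $\zeta$ satisfies $\<(\zeta,1),y^X\>\ge0$ for all $X$. So Farkas' lemma gives $\mu_X\ge0$ with $\sum_X\mu_Xy^X=(0,-1)$. By Carath\'eodory's theorem we may assume that the vectors used are linearly independent, and then $\sum_X\mu_X\le1/\delta$ by Cramer's rule. Taking the scalar product with $(\xi,1)$ yields $-1>-1$, which is absurd.

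(i) It suffices to find a set $\Omega\subset\{x'\in\Z^{m-1}:\|x'\|\le W\}$ containing $0$, and $g:\Omega\to[0,\infty)$ with $g(0)=0$, such that for each $x'\in\Omega$ some $X\in\cX$ satisfies
\begin{equation}\label{eq:potential}
x'+y'\in\Omega\quad\text{and}\quad g(x'+y')+y_m<g(x')\qquad\text{for all }y\in X.
\end{equation}
Indeed, the sites with $x'\in\Omega$, $x_m>0$ and $g(x')+x_m\le L$ can then be infected in order of increasing $g(x')+x_m$.

Let $\beta=(R+1)/\delta$. With $z$ ranging over $\{-R,\dots,R\}^{m-1}$, put
\[g(x')=\min\Big\{\frac\delta2\sum_zt_z^2\ :\ \sum_zt_zz=x',\ t_z\in[-\beta,\beta]\Big\},\]
and let $\Omega$ be the set of $x'\in\Z^{m-1}$ for which the constraints can be met. Fix $x'\in\Omega$ and a minimiser $(t_z)$. The constraints are linear, so there is a Lagrange multiplier $\xi$ such that each $t_z$ minimises $\delta t^2/2-t\<\xi,z\>$ over $t\in[-\beta,\beta]$. Choose $X$ with $\<\xi,y'\>+y_m\le-\delta$ for all $y\in X$. For such $y$,
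\[\delta t_{y'}\le\max(\<\xi,y'\>,-R-1)\le-y_m-\delta.\]
So $t_{y'}+1\le\beta$. Increasing $t_{y'}$ by $1$ changes the cost by $\delta t_{y'}+\delta/2<-y_m$, which proves~\eqref{eq:potential}.

For the linear bound when $m=2$ we use a polygonal $g$, as with the quasi-stable directions of~\cite{BSU}. The values of $\xi$ served by a given $X$ form an open interval. Choose distinct $X_1,\dots,X_n$ whose intervals $J_1,\dots,J_n$ are such that $J_1$ is unbounded below, $J_n$ is unbounded above, and there are points $\xi_j\in J_j\cap J_{j+1}$. Then $y'\ge0$ on $X_1$ and $y'\le0$ on $X_n$. Let $\Omega=\Z\cap[2R,2Rn]$, and let $g$ be continuous with slope $\xi_j$ on $[2Rj,2R(j+1)]$. If $x'\in\Omega$, $|x'-2Rj|\le R$ and $y\in X_j$, then $x'+y'\in\Omega$ and $g(x'+y')-g(x')=\xi y'$ for some $\xi\in J_j$. This gives~\eqref{eq:potential}. It remains to translate so that $g$ attains the minimum value $0$ at $0$.

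(ii) For $m=2$ this is clear. For $m\ge3$, apply the first paragraph in dimension $m-1$, with a largest coordinate of $x'$, suitably signed, in the role of the last one. We get $X$ with $\<x',y'\>\le-\delta\|x'\|$ for all $y\in X$. Then $\|x'+y'\|_2^2-\|x'\|_2^2\le-2\delta\|x'\|+mR^2<0$.
\end{proof}

\subsection{Random growth}
For $N,Q\subset\Z^d$ write
\[[Q]_N=\big[(Q+N)\cup(A\cap(Q+B))\big].\]
Let $V$ be a rational subspace of $\R^d$, let $N$ be finite and let $\ell=\ell(p)\ge1/p$. We say that $(V,N)$ is an \emph{$\ell$-rule} if there is $c>0$ such that, for all small $p$ and all $R\ge\ell$,
\[\Pr_p\big(0\notin[V\cap B(0,R)]_N\big)\le\exp\big(-(R/\ell)^c\big).\]
Informally, a flat face parallel to $V$ and much wider than $\ell$ is likely to gain a site. The property is preserved by increasing $N$ or $\ell$.

\begin{prop}\label{prop:growth}
Let $V$ be a rational subspace of dimension $m\ge1$, let $w\in V\cap\Z^d\setminus\{0\}$ and let $N\subset\Z^d$ be finite. Consider finitely many $\ell$-rules $(V_i,N\cup N_i)$ with $V_i,N_i\subset V$. Assume that
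\begin{equation}\label{eq:hyp}
\text{for each $v\in V$ with $\<v,w\>>0$, some $i$ satisfies $V_i\perp v$ and $N_i\subset\bH_v$.}
\end{equation}
Then $(V,N)$ is a $T$-rule, where $T=\exp(\ell\log^C\ell)$ if $m\le2$ and $T=\exp(\ell^C)$ if $m\ge3$.
\end{prop}
\begin{proof}
We may assume that $w$ is primitive. Identify $V\cap\Z^d$ with $\Z^m$ through a basis ending with $w$. Set $T_1=p^{-C}$, $T_2=\exp(\ell\log^C\ell)$ and $T_m=\exp(\ell^C)$ for $m\ge3$. We prove by induction on $m$ that, for suitable constants,
\begin{equation}\label{eq:thin}
\Pr_p\big(0\notin[Q(R,T_mR^C)]_N\big)\le e^{-R^c}
\end{equation}
for all $R\ge1$ if $m=1$, and for all $R\ge\ell^C$ if $m\ge2$. The cylinder in~\eqref{eq:thin} lies in $B(0,CT_mR^C)$. So $(V,N)$ is then a $T_m\ell^{C'}$-rule for $C'$ large, which proves the proposition.

First apply~\eqref{eq:hyp} to a vector $v_0$ which is orthogonal to no non-zero $V_i$. The resulting index, say $i=0$, has $V_0=\{0\}$. Let $R\to\infty$ in the definition of an $\ell$-rule. Since $A\cap B$ is empty with positive probability, we get
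\begin{equation}\label{eq:sure}
0\in[N\cup N_0],\qquad N_0\subset\bH_{v_0}.
\end{equation}

\paragraph{Base.} If $m=1$, then $N_0$ consists of negative multiples of $w$. By~\eqref{eq:sure}, the origin is infected as soon as the negative half of the cylinder contains a run of $C$ consecutive sites of $A$. This gives~\eqref{eq:thin}.

\paragraph{Sideways rules.} Let $m\ge2$. Take a finite $E\subset V\cap\Z^d$ containing $w$, all the $N_i$ and a spanning set of each $V_i$. For non-zero $v\in V$ orthogonal to $w$, put $V'=\spn(E\cap v^\perp)$ and $N'=E\cap\bH_v$. There are finitely many such pairs $(V'_j,N'_j)$, and $w\in V'\subsetneq V$.

The pair $(V',N\cup N')$ satisfies the hypotheses of the proposition. To see this, let $v'\in V'$ with $\<v',w\>>0$. A single index $i$ serves $v+\eta v'$ in~\eqref{eq:hyp} for a sequence $\eta\downarrow0$. Then $V_i$ is orthogonal to both $v$ and $v'$, so $V_i\subset V'$. Also $N_i\setminus N'\subset V'\cap\bH_{v'}$. So we may use the $\ell$-rule $(V_i,N\cup N'\cup(N_i\setminus N'))$. By induction,~\eqref{eq:thin} holds for each $(V'_j,N\cup N'_j)$, with $T'=T_{m-1}$ in place of $T_m$.

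Write $V_i(R)=V_i\cap Q(R,R)$ and $V'_j(R)=V'_j\cap Q(R,T'R^C)$. Call $x\in V\cap\Z^d$ \emph{$R$-good} if
\[x\in[x+V_i(R)]_{N\cup N_i}\quad\text{and}\quad x\in[x+V'_j(R)]_{N\cup N'_j}\qquad\text{for all $i$ and $j$.}\]
This event is increasing. Let $R_1=\ell\log^{C_3}\ell$ if $m=2$ and $R_1=\ell^{C_3}$ if $m\ge3$. Changing bases distorts the cylinders by bounded factors only. So there is $c>0$ such that, for $C_3$ large enough,
\begin{equation}\label{eq:good}
\Pr_p(x\text{ is not $R$-good})\le e^{-(R/\ell)^c}\ \text{ for }R\ge R_1,\qquad(R_1/\ell)^c\ge\log^2(T'R_1).
\end{equation}

Put $X_i=N_i+V_i(R)$ and $Y_j=N'_j+V'_j(R)$. These sets act as rules at $R$-good sites in the following sense. Suppose that $x$ is $R$-good, that $Q\supset x+Q(R,T'R^C)$, and that $[Q]_N$ contains $x+X_i$ or $x+Y_j$. Then $x\in[Q]_N$. Below, ``infected'' means belonging to $[Q]_N$, for a cylinder $Q$ containing this neighbourhood of every site used.

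For $R\ge R_1$, the sets $X_i$ satisfy the hypothesis of Lemma~\ref{lem:tube}(i), with $2R$ in place of $R$. The projections of the $Y_j$ along $w$ satisfy that of (ii). Let $W=W(R)\ge2R$ be large enough for both conclusions. We take $W=CR$ if $m=2$ and $W=R^C$ otherwise. Let $K(R)=Q(2W,2W)$.

\paragraph{Doubling.} Suppose that $K(R)$ is infected and that all sites of $Q(2W,L)$ are $R$-good. By Lemma~\ref{lem:tube}(i),
\begin{equation}\label{eq:move}
\text{all $x$ with $\|x'\|\le W$ and $0\le x_m\le L$ are infected.}
\end{equation}

List the points $x'$ with $\|x'\|_2\le2mW(2R)$ as $x'_1,\dots,x'_n$, in order of increasing Euclidean norm. Let $\Delta\le T'R^C$ bound $|y_m|$ on all the $Y_j$, and set $\tau=n\Delta+2W(2R)$. Assume that all sites of $Q(R^C,T'R^C)$ are $R$-good, for a large enough $C$. We claim that $(x'_i,x_m)$ is infected whenever $i\Delta\le x_m\le2\tau-i\Delta$. If $\|x'_i\|\le W$, this follows from~\eqref{eq:move} with $L=2\tau$. Otherwise it follows by induction on $i$, since by Lemma~\ref{lem:tube}(ii) some $Y_j$ uses only earlier lines. In particular, $K(2R)+\tau w$ is infected.

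\paragraph{Nucleation.} Let $K=K(R_1)$. If $(K+N_0)\setminus K\subset A$, then by~\eqref{eq:sure} the sites of $K$ are infected in order of increasing $\<\cdot,v_0\>$. This event has probability at least $2\theta:=p^{CW(R_1)^{m-1}}$.

Let $R=2^kR_1$. Let $\cE$ be the event that, in addition, the goodness assumptions hold for the $k$ successive doublings of $K$. By~\eqref{eq:good}, one of these assumptions fails with probability at most
\[\sum_{i\ge0}T'(2^iR_1)^C\exp\big(-(2^iR_1/\ell)^c\big)\le\frac12.\]
Increasing events are positively correlated~\cite{Har}, so $\Pr_p(\cE)\ge\theta$. For a suitable cylinder $Q=Q(R^C,T'R^C)$, the event $\cE$ depends only on $A\cap(Q+B)$. It implies that $Q\cap[Q]_N$ contains a translate of $K(R)$ by a multiple of $w$. By the choice of $R_1$ and $W$, we have $T'/\theta\le T_m$ if the constant in $T_m$ is large.

Now consider $\lceil R/\theta\rceil$ independent translates of $\cE$ along the negative $w$-axis, spaced $T'R^C$ apart. They fit in $Q(R^C,T_mR^C)$, and with probability at least $1-e^{-R}$ one of them occurs. If, moreover, all sites of this cylinder are $R$-good, then~\eqref{eq:move} infects the origin. Therefore, with larger constants,
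\[\Pr_p\big(0\notin[Q(R^C,T_mR^C)]_N\big)\le e^{-R}+T_mR^Ce^{-(R/\ell)^c}\le e^{-R^{c/3}}\]
once $R$ exceeds a large power of $\ell$. Every large width lies between $R^C$ and $(2R)^C$ for one of these values of $R$, so~\eqref{eq:thin} follows.
\end{proof}

\subsection{Conclusion}
Let $u$ be an essential flag of length $d-1$. Apply Lemma~\ref{lem:1d}, in a $1$-tree containing $u$, to a set $Z$ of size $\alpha(u)$ with $\bar Z$ infinite. We obtain $S$, $e$ and a finite $N\subset\bH_u$ with $S\subset[Z\cup N]$ and $S+e\subset[S\cup N]$. Since $\bH_u-x\subset\bH_u$ for $x\notin\bH_u$, we may translate $Z$, $S$ and $N$ so that $0\in S$. By induction on $j$, followed by a translation,
\begin{equation}\label{eq:line}
0\in\big[(Z-je)\cup(N+\{0,-e,\dots,-je\})\big]\qquad\text{for all }j\ge0.
\end{equation}
The essential flags are finite in number and do not depend on $D$. So we may increase $D$ until $B$ contains all these sets $Z$ and $N$.

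Let $N_u=B\cap\bH_u$, and for large constants $C$ set
\[\ell_1=Cp^{-\alpha},\qquad\ell_2=\exp(\ell_1\log^C\ell_1),\qquad\ell_m=\exp(\ell_{m-1}^C)\quad(m\ge3).\]
Call a flag \emph{easy} if it is free with difficulty $0$, or essential with difficulty at most $\alpha$.

\paragraph{Claim.} If $u$ is an easy flag of length $d-m$, with $1\le m\le d$, then $(V_u,N_u)$ is an $\ell_m$-rule.

\begin{proof}
There are finitely many pairs $(V_u,N_u)$, so the constants can be chosen uniformly. If $u$ is unstable, then $0\in[N_u]$ and there is nothing to prove. Let $u$ be stable. We use induction on $m$.

If $m=1$, then $u$ is essential and $e\in V_u$. Among the sets $Z-je$ with $0\le j\le R/\|e\|$ there are $cR$ disjoint ones. By~\eqref{eq:line} it suffices that one of them is contained in $A$. This fails with probability at most $\exp(-cRp^\alpha)$.

Let $m\ge2$. If $V_u=u^\perp$, take $w$ from Lemma~\ref{lem:flags}(iv). Otherwise $u$ is free and stable, so $V_u\ne\{0\}$, and we take any non-zero $w\in V_u\cap\Z^d$. In both cases all children $(u,v)$ with $\<v,w\>>0$ are easy; in the second case this was shown in the proof of Lemma~\ref{lem:flags}(iii). For such $v\in V_u$ the pair $(V_{(u,v)},N_{(u,v)})$ is thus an $\ell_{m-1}$-rule. Moreover,
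\[V_{(u,v)}\subset V_u\cap v^\perp,\qquad N_{(u,v)}=N_u\cup(B\cap V_u\cap\bH_v).\]
As $\dim V_u\le m$, Proposition~\ref{prop:growth} completes the induction.
\end{proof}

The empty flag is easy, so $(\R^d,\varnothing)$ is an $\ell_d$-rule. Given a large $n$, choose $p$ so that $\ell_d=\sqrt n$, and take $R=n/4$. The probability that some site of the torus is never infected is at most $n^d\exp(-(\sqrt n/4)^c)$, which tends to $0$. Hence $p_c(n)\le p$. Finally,
\[\log_{(d-1)}n=\Theta(\log\ell_2)=\Theta\big(p^{-\alpha}\log^C(1/p)\big),\]
which gives the upper bound and completes the proof of Theorem~\ref{th:main}.\qed

\section{Open problems}
In the plane only two logarithmic corrections occur~\cite{BDMS}, and the same two appear for the anisotropic models in all dimensions~\cite{Bla}.

\begin{ques}
For $r=d\ge3$, is $p_c(n)^\alpha\log_{(d-1)}n$ always of order $(\log_{(d)}n)^\kappa$ for some $\kappa$? If so, which values of $\kappa$ occur?
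\end{ques}

For $r<d$ the growth in Definition~\ref{def:alpha} would take place on a face of dimension at least two, where Lemma~\ref{lem:1d} has no analogue. The following question from~\cite{BBMSupper} is therefore not addressed here.

\begin{ques}
For $2\le r<d$, can $p_c(n)$ be described in terms of supercritical families?
\end{ques}

\begin{ques}
For $r=d\ge3$, does the difficulty $\alpha$ also govern the infection time of the associated kinetically constrained model?
\end{ques}

\end{document}
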